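\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{prop}{section}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\N}{\nabla}
\newcommand{\bN}{\overline{\nabla}}
\newcommand{\del}{\partial}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\DD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\renewcommand{\i}{\sqrt{-1}}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The Calabi--Yau theorem in generalized K\"ahler geometry}
\author{Claude}
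\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that generalized K\"ahler--Ricci flow on a compact manifold exists for all time and converges exponentially to a steady soliton whenever the initial structure has a Ricci potential. This is a linear condition which reduces to $c_1=0$ in the K\"ahler case, and it characterizes the generalized K\"ahler classes containing a steady soliton. We assume no K\"ahler background and place no restriction on the torsion class or the Poisson tensor. As a special case we prove the generalized K\"ahler Calabi--Yau conjecture of Apostolov, Fu, Streets and Ustinovskiy.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is to determine which generalized K\"ahler classes contain a fixed point of the $B$-field renormalization group flow, and to show that the flow finds it. We state the results here and comment on their physical meaning in Section \ref{s:phys}. Throughout, $M$ is compact and connected, of real dimension $2n$.

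\begin{defn}[\cite{GHR,GuaK}]
A \emph{generalized K\"ahler structure} on $M$ consists of a metric $g$, two compatible complex structures $I,J$, and a closed three-form $H$, such that
\[
\N^+I=0,\qquad \N^-J=0,\qquad \text{where }\ \N^\pm=D\pm\tfrac12g^{-1}H
\]
and $D$ is the Levi-Civita connection.
\end{defn}

Let $\omega=g(I\cdot,\cdot)$, and let $\theta=\theta_I$ and $\theta_J$ be the Lee forms. Streets and Tian \cite{ST3} proved that these structures are preserved by the \emph{generalized K\"ahler--Ricci flow}
\begin{equation}\label{flow}
\del_tg=-2\Rc+\tfrac12H^2,\quad \del_tH=-dd^*H,\quad \del_tI=L_{\theta_I^\sharp}I,\quad \del_tJ=L_{\theta_J^\sharp}J.
\end{equation}
Pulled back by the flow of $-\theta^\sharp$, this fixes $I$ and becomes the pluriclosed flow $\del_t\omega=-2\rho^{1,1}$ of \cite{ST1,ST2}, where $\rho$ is the Ricci form of $\N^+$. In \cite{ST3} they also posed the problem of classifying the solutions which move only by diffeomorphisms. By \cite{OSW} these \emph{steady solitons} are the structures for which
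\[
\Rc^+_f:=\Rc-\tfrac14H^2+D^2f-\tfrac12\left(d^*H+i_{\N f}H\right)
\]
vanishes for some function $f$. As in K\"ahler geometry, one looks for them within a class.

\begin{defn}[\cite{GS,AFSU}]
A family $(g_t,I,J_t)$ of generalized K\"ahler structures is the \emph{Hamiltonian deformation} generated by functions $\phi_t$ if
\[
\del_t\omega=2\big(d(d\phi\circ J)\big)^{1,1},\qquad \del_tJ=L_{X_\phi}J,\qquad X_\phi^\flat=d\phi\circ(JI-IJ).
\]
Two structures lie in the same \emph{generalized K\"ahler class} if they are joined by such a deformation.
\end{defn}

\begin{defn}
A pair of real functions $(f,\Phi)$ is a \emph{Ricci potential} for $(g,I,J)$ if
\begin{equation}\label{pot}
\Rc_f^+(X,Y)=(\N^+_{JX}d\Phi)(IY)\qquad\text{for all }X,Y.
\end{equation}
\end{defn}

Equation \eqref{pot} is linear in $(f,\Phi)$. It says that the initial velocity of the flow is tangent to the generalized K\"ahler class, modulo diffeomorphisms. For a K\"ahler metric, $I=J$, it is solvable exactly when $c_1(M)=0$, and one takes $\rho=dd^c\Phi$ and $f=-\Phi$. Our main result is that it is the only condition needed in general.

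\begin{thm}\label{main}
Let $(M,g,I,J)$ be a compact generalized K\"ahler manifold with a Ricci potential. Then the solution of \eqref{flow} with this initial data exists on $[0,\infty)$. After pulling back by a family of diffeomorphisms it is a Hamiltonian deformation, and it converges exponentially in $C^\infty$ to a steady soliton in the generalized K\"ahler class of $(g,I,J)$.
\end{thm}

A soliton has the Ricci potential $(f,0)$, so we obtain an existence criterion in every dimension.

\begin{cor}
A generalized K\"ahler class on a compact manifold contains a steady soliton if and only if one of its members has a Ricci potential.
\end{cor}

No stability condition appears, in contrast with general pluriclosed metrics \cite{GFJS}. For $I=J$, Theorem \ref{main} is the theorem of Yau \cite{Yau} and Cao \cite{Cao} on manifolds with $c_1=0$.

A generalized K\"ahler structure has \emph{holomorphically trivial canonical bundles} if its two generalized complex structures are defined by global closed pure spinors. It is a \emph{generalized Calabi--Yau geometry} if in addition the two Mukai volume forms have constant ratio. The following statement was conjectured by Apostolov, Fu, Streets and Ustinovskiy \cite[Introduction]{AFSU}, in both an elliptic and a parabolic form.

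\begin{thm}\label{CY}
Let $(M,g,I,J)$ be a compact generalized K\"ahler manifold with holomorphically trivial canonical bundles. Then its generalized K\"ahler class contains a unique generalized Calabi--Yau geometry, whose metric is K\"ahler and Ricci-flat for both of its complex structures. The generalized K\"ahler--Ricci flow, in the gauge fixing $I$, exists for all time and converges exponentially to it.
\end{thm}

The uniqueness and the K\"ahler property of such a geometry are due to \cite{AFSU}, as is global existence when $(M,I)$ is assumed K\"ahler, and convergence when a solution is assumed to exist. That work extends \cite{AS}. Streets \cite{Str26} has recently determined the existence time of pluriclosed flow on every K\"ahler background. For non-K\"ahler manifolds, steady solitons on surfaces are constructed and classified in \cite{Str19,SU,ASU,ZZ}, and convergence on Bismut-flat backgrounds is proved in \cite{GFJS}. The problem of formulating a general existence statement for solitons in higher dimensions is raised in \cite{AFSU}.

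The equation has no global scalar reduction, so Yau's estimates are unavailable. We replace them by two arguments. In Section \ref{s:decay} we show that $\Phi$ decays exponentially, by following the entropy of a heat kernel as both of its time endpoints move. This rests on Perelman's energy \cite{Per,OSW} and on heat kernel techniques as in \cite{Ham,HN}. Chow and Liao \cite{CL} have also used entropy to reprove the Calabi--Yau theorem. In Section \ref{s:discs} we bound the metric from below by a maximum principle on the space of holomorphic discs. This is an analytic form of Mori's bend-and-break \cite{Mori}, and it draws on the link between discs and holomorphic martingales in \cite{BS,Pol}. A related recent result, passing from the absence of entire curves to positivity of the canonical bundle, is \cite{OAI}. Section \ref{s:pot} contains the identities we need, and the theorems are proved in Sections \ref{s:proof} and \ref{s:CY}.

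\section{Physical interpretation}\label{s:phys}

This section is heuristic and is not used later. A generalized K\"ahler manifold is the target of a sigma model with $N=(2,2)$ supersymmetry \cite{GHR}, and \eqref{flow} is its one-loop renormalization group flow. Hamiltonian deformations play the role of $D$-terms. Thus \eqref{pot} says that, up to a field redefinition, the one-loop counterterm is a global $D$-term, and $f$ is the dilaton. Theorem \ref{main} says that every such compact model flows to a fixed point. The $D$-terms are irrelevant however large they are, and no singularity forms on the way. As in \cite{ST3}, this concerns only the first order in $\alpha'$.

\section{Ricci potentials}\label{s:pot}

We use standard facts from \cite{GFS,IP} in the following conventions. Repeated frame indices are summed, $R^\pm(X,Y,Z,W)=g(R^\pm(X,Y)Z,W)$, and $\Rc^+(X,Y)=R^+(e_a,X,Y,e_a)$. Since $dH=0$,
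\begin{equation}\label{pair}
R^+(X,Y,Z,W)=R^-(Z,W,X,Y).
\end{equation}
For a one-form $\xi$ we write $\N^+\xi(X,Y)=(\N_X^+\xi)(Y)$, so that $\Rc_f^+=\Rc^++\N^+df$ and
\begin{equation}\label{dxi}
d\xi(X,Y)=(\N^+_X\xi)(Y)-(\N^-_Y\xi)(X)=(\N^-_X\xi)(Y)-(\N^+_Y\xi)(X).
\end{equation}
Let $\bN$ act on two-tensors by $\N^-$ in the first slot and $\N^+$ in the second. Let $\dv_1,\dv_2$ be its divergences in the two slots, and let a label $f$ indicate the weight $e^{-f}$. Put $R_f=R-\frac1{12}|H|^2+2\Delta f-|\N f|^2$. The Ricci and Bianchi identities give
\begin{equation}\label{bianchi}
\dv^f_2\N^+\xi=d\dv_f\xi+\Rc_f^+(\cdot,\xi^\sharp),\qquad \dv^f_1\Rc_f^+=\dv_2^f\Rc_f^+=\tfrac12dR_f.
\end{equation}
If $\rho_C$ and $\Delta^C$ are the Chern--Ricci form and the Chern Laplacian of $(g,I)$, then
\begin{equation}\label{rho}
\rho=\rho_C-d(\theta\circ I),\qquad \rho(\cdot,I\cdot)=\Rc^++\N^+\theta,\qquad \Delta^C=\Delta-\theta^\sharp.
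\end{equation}
We denote the right side of \eqref{pot} by $h_\Phi(X,Y)$. For a two-tensor $k$, define an endomorphism $S(k)$ by $g(S(k)Y,X)=k(X,IY)+k(IX,Y)$.

\begin{lemma}\label{lie}
Let $\eta$ be a one-form, $Z=(\eta\circ I)^\sharp$, and $k(X,Y)=(\N^-_{IY}\eta)(X)$. Then
\[
\N^+Z^\flat=k+d\eta(\cdot,I\cdot),\qquad L_ZI=-S(k).
\]
If $\eta=d\Phi\circ J$ then $k=h_\Phi$. Moreover $L_{\theta^\sharp}I=S(\Rc^+)$ and $L_{\N f}I=-S(\N^+df)$.
\end{lemma}

\begin{proof}
The first identity, and the claim that $k=h_\Phi$, follow from \eqref{dxi}. From $[Z,Y]=\N^+_ZY-\N^-_YZ$ we get $(L_ZI)Y=-\N^-_{IY}Z+I\N^-_YZ$. Hence by \eqref{dxi}
\[
g((L_ZI)Y,X)=-\N^+Z^\flat(X,IY)-\N^+Z^\flat(IX,Y)+dZ^\flat(X,IY)+dZ^\flat(IX,Y).
\]
Since $I$ is integrable, the last two terms add up to $d\eta(IX,IY)-d\eta(X,Y)$. This gives $L_ZI=-S(k)$. For the last two identities take $\eta=-\theta\circ I$ and $\eta=-df\circ I$, and use \eqref{rho} together with $S(\gamma(\cdot,I\cdot))=0$ for $\gamma$ of type $(1,1)$.
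\end{proof}

\begin{lemma}\label{scal}
If $(f,\Phi)$ is a Ricci potential then $R_f+|\N\Phi|^2$ is a constant $\lambda$.
\end{lemma}

\begin{proof}
Let $\zeta=d\Phi\circ I$ and $q=\dv_f\zeta$, so that $h_\Phi(X,Y)=\N^+\zeta(JX,Y)$. By \eqref{bianchi} and \eqref{pot},
\[
\tfrac12dR_f(X)=dq(JX)+h_\Phi(JX,\zeta^\sharp)=dq(JX)-\tfrac12X|\N\Phi|^2.
\]
Thus $dq\circ J$ is exact. So $q$ is $J$-pluriharmonic, hence constant.
\end{proof}

Now let $(g_t,H_t,I_t,J_t)$ solve \eqref{flow} on its maximal interval $[0,T)$, and put $\Box=\del_t-\Delta$. Extend the initial Ricci potential by
\begin{equation}\label{heat}
\Box\Phi=0,\qquad \Box f=\tfrac16|H|^2-\lambda.
\end{equation}
The evolution equations in the next proof are known in various forms \cite{GFS,KS,SSV}. We derive them in the form we need.

\begin{prop}\label{preserve}
For all $t$, the pair $(f,\Phi)$ is a Ricci potential and $R_f=\lambda-|\N\Phi|^2$. Moreover, if $\Box u=0$ then
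\begin{equation}\label{boch}
\Box|\N u|^2=-2|\N^+du|^2.
\end{equation}
\end{prop}

\begin{proof}
Write $H=H_0+db$ with $\del_tb=-d^*H$, so that $h:=\del_t(g-b)=-2\Rc^+$. Let vectors in a $\N^+$ slot evolve by $\dot Y=\Rc^+(\cdot,Y)^\sharp$, and vectors in a $\N^-$ slot by $\dot X=\Rc^+(X,\cdot)^\sharp$. Both evolutions are isometric. Let $D_t$ be the time derivative of tensors evaluated on such vectors. By Lemma \ref{lie}, $D_tI=0$ in the $\N^+$ slots. Symmetrically, $D_tJ=0$ in the $\N^-$ slots.

Put $A_X=[D_t,\N^+_X]$ for time-independent $X$. Varying $\N^+$ and then using the contracted second Bianchi identity for $\N^-$, with \eqref{pair}, gives
\begin{align*}
g(A_XY,Z)&=\tfrac12\left[\bN_Yh(X,Z)-\bN_Zh(X,Y)+h(X,H(Y,Z)^\sharp)\right]\\
&=(\bN_aR^+)(e_a,X,Y,Z).
\end{align*}
Here $\bN$ acts on $R^+$ by $\N^-$ on the first pair of slots and by $\N^+$ on the second. Define
\[
\mathring Rk(X,Y)=R^+(e_a,X,e_b,Y)k(e_a,e_b),\qquad \cL k=\bN_a\bN_ak-2\mathring Rk.
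\]
For a one-form $\xi$, the tensors $D_t\N^+\xi-\N^+D_t\xi$ and $\cL\N^+\xi-\N^+\Delta^+\xi$ both take the value $A_X\xi+\N^+_{\dot X}\xi$ on $X$. The first is immediate and the second is the Ricci identity. Also $(D_t-\Delta^\pm)du=d\Box u$ by \eqref{bianchi}, where $\Delta^\pm=\N^\pm_a\N^\pm_a$. This proves \eqref{boch} and
\begin{equation}\label{comm}
(D_t-\cL)\N^+du=\N^+d\Box u.
\end{equation}

Next we vary $\Rc^+$. The variation of the curvature is $d^{\N^+}A$, and
\[
d^{\N^+}A(e_a,X)=(\N_aA)_X-(\N_XA)_{e_a},
\]
with $\N^-$ acting on the form index in the first term and $\N^+$ in the second. From the first formula for $A$,
\begin{align*}
2g(A_{e_a}Y,e_a)&=(d\tr h-\dv_1h)(Y),\\
2g((\N_aA)_XY,e_a)&=(\N^-_Y\dv_2h)(X)-\bN_a\bN_ah(X,Y)\\
&\qquad+\mathring Rh(X,Y)+h(X,e_b)\Rc^+(e_b,Y).
\end{align*}
The motion of $e_a$ and $X$ adds $\frac12\mathring Rh(X,Y)-\frac12h(X,e_b)\Rc^+(e_b,Y)$. Hence
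\[
D_t\Rc^+(X,Y)=-\tfrac12\cL h(X,Y)+\tfrac12(\N_Y^-\dv_2h)(X)+\tfrac12\N^+_X(\dv_1h-d\tr h)(Y).
\]
Insert $h=-2\Rc^+$, and use \eqref{bianchi} and $\tr\Rc^+=R-\frac14|H|^2$. We get $(D_t-\cL)\Rc^+=-\frac16\N^+d|H|^2$. With \eqref{heat} and \eqref{comm}, both $\Rc_f^+$ and $\N^+d\Phi$ are therefore annihilated by $D_t-\cL$.

By \eqref{pair}, $R^+$ is $J$-invariant in its first pair of slots and $I$-invariant in its second. So $D_t-\cL$ commutes with $k\mapsto k(J\cdot,I\cdot)$, and it annihilates $\Rc^+_f-h_\Phi$. This tensor vanishes initially, hence for all time. Finally, $\Box R_f=2|\Rc_f^+|^2$ by \cite{Str23}, so $\Box(R_f+|\N\Phi|^2)=0$ by \eqref{boch}.
\end{proof}

Let $\mu=e^{-f}dV_g$, $\eta=d\Phi\circ J$, and
\[
Z=(\eta\circ I)^\sharp,\qquad V=\theta^\sharp-\N f+Z.
\]
The \emph{gradient gauge} is the pullback of the solution by the flow of $-\N f$. The \emph{Hamiltonian gauge} is its pullback by the flow of $Z-\N f$. In each gauge, $\Box$ denotes the pulled-back heat operator.

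\begin{prop}\label{grad}
In the gradient gauge $\Box=\del_t-\Delta_f$, where $\Delta_f=\Delta-\N f$, and
\[
\del_t\mu=|\N\Phi|^2\mu,\qquad (\del_t\Delta_f)u=2\ip{\Rc_f^+,\N^+du}.
\]
In any gauge and for any function $q$,
\begin{equation}\label{int}
\frac d{dt}\int q\,d\mu=\int\left(\Box q+|\N\Phi|^2q\right)d\mu.
\end{equation}
In particular $\mu_t(M)$ is bounded above and below by positive constants.
\end{prop}

\begin{proof}
From \eqref{flow} and \eqref{heat} we get $\del_t\mu=(\lambda-R_f)\mu$. This gives the first identity and \eqref{int}. Taking $q=e^\Phi$ shows that $\int e^\Phi d\mu$ is constant, and $\Phi$ is bounded. For any variation,
\[
(\del_t\Delta_f)u=-\ip{\del_tg,D^2u}-\ip{\dv_f\del_tg-d\,\del_t\log\mu,du}.
\]
Let $\Sigma$ and $\Lambda$ be the symmetric and skew parts of $\Rc_f^+$. Then $\del_tg=-2\Sigma$, and \eqref{bianchi} reads $2\dv_f\Sigma(X)=dR_f(X)-\ip{\Lambda,i_XH}$. The right side above is thus $2\ip{\Sigma,D^2u}-\ip{\Lambda,i_{\N u}H}$, as claimed.
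\end{proof}

\begin{prop}\label{ham}
In the Hamiltonian gauge the following hold.
\begin{enumerate}
\item $I$ is fixed, and the solution is the Hamiltonian deformation generated by $\Phi$.
\item $V$ is a real holomorphic vector field independent of $t$, and $\Box=\del_t-\Delta^C-V$.
\item The two-form $F_t=\omega_0+2\int_0^td\eta$ has $F^{1,1}=\omega$ and satisfies
\[
\del_tF=-2\rho+L_VF+B,
\]
where $B$ is independent of $t$ and $B^{1,1}=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{lie}, $\del_tI=L_VI=S(\Rc_f^+-h_\Phi)=0$. Pulling back by the flow of a vector field $Y$ adds $2\N^+Y^\flat$ to $\del_t(g-b)$, if we change $b$ by a suitable exact form. Hence
\[
\del_t(g-b)=-2h_\Phi+2\N^+Z^\flat=2d\eta(\cdot,I\cdot),
\]
and $\del_t\omega=2(d\eta)^{1,1}$. Equation \eqref{pot} is invariant under $(I,J,H)\mapsto(J,I,-H)$. So $J$ is fixed in the gauge with $Z$ replaced by $(d\Phi\circ IJ)^\sharp$, and therefore $\del_tJ=L_{X_\Phi}J$.

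(2) We have seen that $L_VI=0$. This gauge is the pluriclosed flow pulled back by the flow of $V$, which gives the formula for $\Box$. Let $w$ be a time-independent local holomorphic function, so that $\Box w=-Vw$ is holomorphic. Pass to the gradient gauge, where $\del_tw=-Zw=\i\ip{\eta,dw}$. We must show that $(\del_t+Z)\Box w=0$. Since $(D_t-\Delta^-)\eta=0$,
\[
\Box(Zw)=Z\Box w+2\i\ip{\N^-\eta,\N^-dw}.
\]
By Lemma \ref{lie}, $\ip{\Rc^+_f,\N^+dw}=-\i\ip{\N^-\eta,\N^-dw}$. Proposition \ref{grad} now gives
\[
\del_t\Box w=-\Box(Zw)-2\ip{\Rc^+_f,\N^+dw}=-Z\Box w.
\]

(3) Let $U=-IV$. By \eqref{pot}, \eqref{rho} and Lemma \ref{lie}, $\N^+U^\flat=-(d\eta+\rho)$. This is skew, so $U$ is a holomorphic Killing field, and
\[
2(d\eta+\rho)=i_UH-dU^\flat.
\]
Thus $U$ preserves $\rho$, $d\eta$ and $\del_tb$. The time derivative of the right side is then
\[
-d\big(\del_t(g-b)(\cdot,U)\big)=2d\,i_Vd\eta=L_V\del_tF.
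\]
So $B=2(d\eta+\rho)-L_VF$ is constant. Its $(1,1)$ part vanishes because $\del_t\omega=-2\rho^{1,1}+L_V\omega$.
\end{proof}

\section{Decay of the potential}\label{s:decay}

In this section we assume $T=\infty$ and work in the gradient gauge. Let $P_{s,t}$ be the solution operator of $\Box u=0$, and define probability measures $\nu=\nu_{x,t;s}$ by $P_{s,t}u(x)=\int u\,d\nu$. For $u_r=P_{s,r}u$, the Bochner formula \eqref{boch} gives
\begin{gather}
2\int_s^t\!\!\int|\N^+du_r|^2d\nu_{x,t;r}\,dr\le\int|\N u|^2d\nu,\label{hess}\\
\int u^2d\nu-\Big(\int u\,d\nu\Big)^2\le2(t-s)\sup|\N u|^2,\qquad |\N u_t|^2\le\frac{(\osc u)^2}{2(t-s)}.\label{poin}
\end{gather}
If $0<u\le1$, it also gives $\Box\big((r-s)|\N u_r|^2/u_r+u_r\log u_r\big)\le0$. This yields Hamilton's estimate \cite{Ham}
\begin{equation}\label{hamilton}
\Big|\N\sqrt{\log(1/u_t)}\Big|^2\le\frac1{4(t-s)}.
\end{equation}
Write $\nu=w\mu_s$ and define
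\[
\cH(x;s,t)=\int\log w\,d\nu.
\]
By Jensen's inequality and the bound on $\mu_s(M)$,
\begin{equation}\label{mass}
\cH(x;s,t)\le C_0\ \text{ and }\ \nu(E)\geq\tfrac12\quad\Longrightarrow\quad\mu_s(E)\geq c(C_0)>0.
\end{equation}

\begin{thm}\label{decay}
There are constants $C,c>0$ such that for all $t\geq1$ and $x\in M$,
\[
\osc\Phi_t+\sup|\N\Phi_t|\le Ce^{-ct},\qquad \cH\big(x;t-1+\tfrac1{2t},t\big)\le C.
\]
\end{thm}

\begin{lemma}\label{HJ}
The function $\cH$ is convex in $s$, and for $0<\kappa\le1$,
\[
\del_t\cH+(1-\kappa)\del_s\cH\le\frac{\sup|\N\Phi_s|^2}{4\kappa}.
\]
\end{lemma}

\begin{proof}
Put $\cI=\int|\N\log w|^2d\nu$ and $a=\int|\N\Phi_s|^2d\nu$. By Propositions \ref{preserve} and \ref{grad},
\[
\del_s\cH=\cI-a=\int R_{f-\log w}\,d\nu-\lambda.
\]
The last integral is the Perelman energy of the conjugate heat solution $\nu$. It is nondecreasing in $s$ by \cite{OSW}, which proves convexity.

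For a fixed function $u$, Duhamel's formula and Proposition \ref{grad} give
\[
(\del_s+\del_t)P_{s,t}u(x)=2\int_s^t\!\!\int\ip{\Rc_f^+,\N^+du_r}\,d\nu_{x,t;r}\,dr.
\]
Now $|\Rc^+_f|=|\N^+d\Phi|$. Applying \eqref{hess} to both $\Phi$ and $u$, we bound the right side by $(a\int|\N u|^2d\nu)^{1/2}$. Take $u=\log w$ and use $\del_s\log\mu=|\N\Phi|^2$. This gives
\[
(\del_s+\del_t)\cH\le\sqrt{a\cI}-a.
\]
Subtracting $\kappa\del_s\cH=\kappa(\cI-a)$ proves the lemma.
\end{proof}

\begin{lemma}\label{contract}
Suppose $t\geq\frac32\tau$ and $\cH(x;t-\tau,t)\le C_0$ for all $x$. Then $\osc\Phi_t\le\vartheta\osc\Phi_{t-3\tau/2}$, where $\vartheta<1$ depends only on $C_0$ and the bound for $\mu(M)$.
\end{lemma}

\begin{proof}
We may assume $\Phi$ is nonconstant. Let $u$ be an affine function of $\Phi$ with range $[0,1]$ at time $t-\frac32\tau$. Put $s=t-\tau$, $\beta=\sqrt{\log(1/u_s)}$ and $m=P_{s,t}\beta$. By \eqref{hamilton} and \eqref{poin}, $\beta$ has variance at most $1$ for each $\nu_{x,t;s}$. So the set
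\[
E_x=\{|\beta-m(x)|<2\}
\]
has $\nu_{x,t;s}$-measure at least $\frac34$, and $\mu_s(E_x)\geq c$ by \eqref{mass}. Two such sets are disjoint when the values of $m$ differ by $4$ or more. Since $M$ is connected and $\mu_s(M)$ is bounded, it follows that $\osc m\le C$.

If $u_t\le\frac12$ everywhere, we are done. Otherwise there is $y$ with $\frac12\le u_t(y)\le\frac14+\sup_{E_y}e^{-\beta^2}$, and so $m(y)\le4$. Then $m\le C+4$ everywhere, and $u_t\geq\frac34e^{-(C+6)^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
For $t\geq1$ the measure $\nu_{x,t;0}$ is an average of the measures $\nu_{y,1;0}$, so $\cH(x;0,t)\le C$. Let $h(t)=\cH(x;t/2,t)$. By convexity, $\del_s\cH\geq2(h-C)/t$ at $s=t/2$. By \eqref{poin}, $|\N\Phi_s|^2\le C/s$. Lemma \ref{HJ} with $\kappa=\frac14$ therefore gives
\[
h'=\left(\del_t+\tfrac34\del_s\right)\cH-\tfrac14\del_s\cH\le\frac{C}{t}-\frac{h}{2t}.
\]
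Hence $h\le C$, uniformly in $x$ and $t\geq1$. Lemma \ref{contract} gives $\osc\Phi_t\le\vartheta\osc\Phi_{t/4}$. So for some $\gamma\in(0,1)$ we have $\osc\Phi_t\le Ct^{-\gamma}$ and $|\N\Phi_t|^2\le Ct^{-1-2\gamma}$.

Now suppose $\tau(1)=\frac12$, $0<\tau'\le1$ and $\tau\le t/2$. Lemma \ref{HJ} with $\kappa=\tau'$ gives
\[
\cH(x;t-\tau(t),t)\le C+\int_1^\infty\frac{\sup|\N\Phi_{r/2}|^2}{4\tau'(r)}\,dr.
\]
The integral is finite for $\tau=\frac12t^{1-\gamma}$. Lemma \ref{contract} and \eqref{poin} then give $\osc\Phi_t+|\N\Phi_t|\le C\exp(-ct^\gamma)$. Consequently the integral is also finite for $\tau=1-\frac1{2t}$. One more application of Lemma \ref{contract} gives exponential decay.
\end{proof}

\section{Holomorphic discs}\label{s:discs}

Here $(M,I)$ is any compact complex manifold, with a fixed Hermitian metric $\hat g$. A \emph{disc} is a holomorphic map $u$ from the open unit disc $\DD$ to $M$. We write $\omega=\i g_{j\bar k}dz^j\wedge d\bar z^k$, $|u'|_g^2=g_{j\bar k}u'^j\overline{u'^k}$, $A(u)=\int_\DD u^*\omega$ and $u_r(z)=u(rz)$. We use the mean value inequality \cite[\S4.3]{MS}: if $A(u)$ is below a threshold depending on $g$, then $|u'(0)|_g^2\le CA(u)$.

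\begin{prop}\label{lower}
Given $\epsilon,R,\delta>0$ there is $C=C(\hat g,\epsilon,R,\delta)$ with the following property. Let $g_t$, $t\in[0,\delta]$, be a smooth solution of pluriclosed flow. Suppose that for every $t$ and every disc $u$,
\begin{equation}\label{K}
A_t(u)\le\epsilon\quad\Longrightarrow\quad|u'(0)|_{\hat g}\le R.
\end{equation}
Then $\tr_{g_\delta}\hat g\le C$.
\end{prop}

The proof uses the following second variation formula.

\begin{lemma}\label{second}
Let $g$ be pluriclosed, and let $u$ be a disc with $A(u)-A(u_r)=O(1-r)$. Then $u$ extends continuously to $\overline\DD$, $u'$ has $L^2$ boundary values, and
\[
\frac d{dr}\Big|_{r=1}A(u_r)=4\pi E,\qquad E:=\frac1{2\pi}\int_{\del\DD}|u'|_g^2.
\]
There is a holomorphic frame $e_1,\dots,e_n$ of $u^*T^{1,0}M$, continuous on $\overline\DD$ and unitary on $\del\DD$. There are holomorphic families of discs $u_{j,\zeta}$ with $u_{j,0}=u$, $u_{j,\zeta}(0)=u(0)$ and $\del_\zeta u_{j,\zeta}|_{\zeta=0}=ze_j$. For a functional $P$ put $\cD P=\sum_j\del_\zeta\del_{\bar\zeta}P(u_{j,\zeta})|_{\zeta=0}$. Then
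\[
\cD A=2\pi n-\int_\DD u^*\rho.
\]
\end{lemma}

\begin{proof}
The mean value inequality gives $|u'|^2\le C/(1-|z|)$, so $u$ extends continuously. By Forstneri\v c \cite[Theorem 1.2]{For}, the graph of $u$ over $\overline\DD$ has a neighborhood in $\mathbb C\times M$ which is fiberwise biholomorphic to an open subset of a vector bundle over a slightly larger disc. This bundle is trivial. In the resulting fiber coordinates $u$ is a map $\tilde u$ to $\mathbb C^n$. The circular means of $|\tilde u'|^2$ are increasing, so the hypothesis puts $\tilde u'$ in the Hardy space $H^2$. The first variation formula follows.

The matrix of $g$ in the fiber coordinates, restricted to $\del\DD$, is positive definite and of class $W^{1,2}$. Hence it equals $a^*a$, where $a^{\pm1}$ are holomorphic on $\DD$ with $W^{1,2}$ boundary values \cite{CG}. Let $e_j$ be the columns of $a^{-1}$, and set $\tilde u_{j,\zeta}=\tilde u+\zeta ze_j$. The area is smooth in $\zeta$. The regularity just obtained lets us apply Stokes' theorem on $|z|\le r$ and let $r\to1$.

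Pull $\omega$ back by $(z,\zeta)\mapsto u_{j,\zeta}(z)$. The equation $\del\bar\del\omega=0$ becomes
\[
\del_\zeta\del_{\bar\zeta}g_{z\bar z}=\del_z\del_{\bar z}g_{\zeta\bar\zeta}+2\operatorname{Re}\del_{\bar z}\tau_j,\qquad \tau_j=\del_\zeta g_{z\bar\zeta}-\del_zg_{\zeta\bar\zeta}.
\]
At $\zeta=0$ we have $g_{\zeta\bar\zeta}=|ze_j|^2$. On $\del\DD$ the frame is unitary, so
\[
\sum_j\del_r|ze_j|^2=2n+\del_r\log\det\big(g(e_j,\bar e_k)\big),\qquad \sum_j\tau_j=-\theta(u').
\]
Integrating against $\i\,dz\wedge d\bar z$ gives
\[
\cD A=2\pi n-\int_\DD u^*\rho_C+\int_{\del\DD}u^*(\theta\circ I),
\]
and \eqref{rho} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Put $p=n+1$ and $\Box=\del_t-\Delta^C$.

\emph{Step 1: a maximum principle.} Fix $x\in M$. We use functionals $P_t$ of two kinds:
\[
\text{(a)}\quad P_t(u)=|u'(0)|^{2p}_{\hat g},\qquad\qquad \text{(b)}\quad P_t(u)=\frac1{2\pi}\int_{\del\DD}v_t\circ u,\quad \Box v=0.
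\]
The second is defined because a disc of finite area has $L^2$ boundary values. In both cases $|P_t|\le C_0$ on discs with $A_t\le\epsilon$. For $\Lambda>4C_0/\epsilon$ let
\[
N(t)=\sup\{P_t(u)-\Lambda A_t(u):u(0)=x,\ A_t(u)\le\epsilon\}.
\]
By \eqref{K}, applied to subdiscs, the competitors form a normal family. Area is lower semicontinuous, and boundary values converge in $L^2$ under weak $W^{1,2}$ convergence. So the supremum is attained at some $u$. Comparison with the constant disc gives $A_t(u)<\epsilon/2$, and it follows that $N$ is Lipschitz.

Comparison with $u_r$ gives $\Lambda(A_t(u)-A_t(u_r))\le P_t(u)-P_t(u_r)$. The right side is $O(1-r)$ in case (a). In case (b) it is $O\big(\sqrt{(1-r)(A_t(u)-A_t(u_r))}\big)$. So Lemma \ref{second} applies to $u$, and $\cD(P_t-\Lambda A_t)\le0$. Since $\del_tA_t=-2\int u^*\rho$, we have $(\del_t-2\cD)A_t=-4\pi n$. The upper left derivative of $N$ therefore satisfies
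\begin{equation}\label{Nprime}
N'(t)\le(\del_t-2\cD)P_t(u)+4\pi n\Lambda.
\end{equation}

\emph{Step 2: discs of small area have small derivative.} Take case (a) and suppose $N(t)>0$, so that $u'(0)\ne0$. Write $u'=\sum c_je_j$. The $c_j$ lie in $H^2$, so $\sum|c_j(0)|^2\le E$. By Cauchy--Schwarz,
\[
\sum_j|\ip{e_j(0),u'(0)}_{\hat g}|^2\geq|u'(0)|_{\hat g}^4/E.
\]
Hence
\[
\cD P\geq p^2|u'(0)|^{2p-4}_{\hat g}\sum_j|\ip{e_j(0),u'(0)}_{\hat g}|^2\geq p^2P/E.
\]
Differentiating the comparison with $u_r$ at $r=1$ gives $2pP\geq4\pi\Lambda E$. Thus $\cD P\geq2\pi p\Lambda$, and \eqref{Nprime} becomes
\[
N'\le-4\pi(p-n)\Lambda=-4\pi\Lambda.
\]
Since $N\le R^{2p}$, a large choice $\Lambda=\Lambda_0(\epsilon,R,\delta)$ forces $N=0$ on $[\delta/2,\delta]$. As $x$ is arbitrary, for such $t$ and every disc with $A_t(u)\le\epsilon$,
\[
|u'(0)|_{\hat g}^{2p}\le\Lambda_0A_t(u).
\]
Apply this to the subdisc of radius $(1-|z|)/2$ about $z$. The mean area of these subdiscs over the circle $|z|=r$ is at most $C(1-r)A_t(u)$. By Jensen's inequality the mean of $|u'|_{\hat g}$ over that circle is at most $C(1-r)^{-1+1/2p}A_t(u)^{1/2p}$. Integrating in $r$,
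\begin{equation}\label{bdry}
\int_{\del\DD}d_{\hat g}(u,u(0))\le CA_t(u)^{1/2p}.
\end{equation}

\emph{Step 3: the heat flow moves functions only slightly.} Fix a smooth embedding $\iota:M\to\mathbb R^k$ and a time $s\in[\delta/2,\delta)$. Let $\Psi$ solve $\Box\Psi=0$ with $\Psi_s=\iota$. Take case (b), with $v$ equal to plus or minus a component of $\Psi$. Since the frame is unitary on $\del\DD$, $(\del_t-2\cD)P_t$ is the boundary mean of $\Box v$, which vanishes. By \eqref{Nprime} and \eqref{bdry},
\[
v_t(x)\le N(t)\le N(s)+4\pi n\Lambda(t-s)\le v_s(x)+\sup_{a\geq0}\big(Ca^{1/2p}-\Lambda a\big)+4\pi n\Lambda(t-s).
\]
Take $\Lambda=(\delta-s)^{-1/2}$. Then $|\Psi-\iota|\le\sigma$ on $[s,\delta]$, where $\sigma\to0$ as $s\to\delta$ at a rate depending only on $\hat g,\epsilon,R,\delta$.

\emph{Step 4: a barrier.} Let $e=\tr_g\hat g$, so that $|\N\iota|_g^2\geq c\,e$ and $|\Delta^C\iota|\le Ce$. The bounded function $b=|\Psi|^2+|\Psi-\iota|^2$ satisfies
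\[
\Box b\le-2|\N\Psi|^2-2|\N(\Psi-\iota)|^2+C\sigma e\le-|\N\iota|^2+C\sigma e.
\]
Fix $s$ so close to $\delta$ that $\Box b\le-\frac c2e$. Along pluriclosed flow, $\del_tg$ equals minus twice the second Chern--Ricci curvature plus a nonnegative torsion term \cite{ST1}. So the Schwarz lemma gives $\Box\log e\le Ce$. For large $K$,
\[
\Box\big(\log((t-s)e)+Kb\big)\le\frac1{t-s}-e.
\]
At a maximum of this quantity we have $(t-s)e\le1$, and the proposition follows.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We use the following results of Garcia-Fernandez, Jordan and Streets \cite{GFJS}; see also \cite{JS}. Let $F$ be a real two-form with $dF=d\omega_0$ whose $(1,1)$ part is a Hermitian metric $g$. It defines a Hermitian metric $G(F)$, with determinant independent of $F$, on a fixed holomorphic bundle whose underlying smooth bundle is $T^{1,0}\oplus T^{*1,0}$:
\[
|X+\xi|_{G}^2=|X|_g^2+|\xi+c_0\,i_XF^{2,0}|_g^2.
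\]
Here $c_0\neq0$ is a universal constant. If $\del_tF=-2\rho$, then $G$ solves the Hermitian Yang--Mills flow with respect to $g_t$. Consequently
\begin{equation}\label{schwarz}
(\del_t-\Delta^C)\log\tr_{\hat G}G\le C(1+\tr_gg_0)
\end{equation}
for any smooth family of background metrics $\hat G$. Moreover, a two-sided bound for $G$ on a time interval gives bounds for all derivatives of $g$ at later times in that interval. In particular the flow continues as long as $G$ is bounded.

\begin{proof}[Proof of Theorem \ref{main}]
We work in the Hamiltonian gauge. Let $\psi_s$ be the flow of $-V$. By Proposition \ref{ham}, for every $t_0$ the forms
\begin{equation}\label{window}
\psi_s^*F_{t_0+s}-\int_0^s\psi_r^*B\,dr
\end{equation}
solve $\del_sF=-2\rho$. Neither $\psi_s$ nor $B$ depends on $t_0$. So estimates for pluriclosed flow on time intervals of length at most one transfer to our gauge with uniform constants. In particular, by \eqref{schwarz}, the function $w=\log\tr_{G(\omega_0)}G(F_t)\geq0$ satisfies
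\begin{equation}\label{boxw}
\Box w\le C(1+\tr_gg_0).
\end{equation}

\emph{Step 1: the lower bound.} Suppose that
\[
L:=\int_0^T\sup|\N\Phi_t|\,dt<\infty.
\]
Let $u$ be a disc, let $\chi$ have compact support in $\DD$, and put $E(t)=\int\chi^2u^*\omega_t$. Since $\del_t\omega=2(d\eta)^{1,1}$ and $|\eta|=|\N\Phi|$,
\[
|E'|=4\Big|\int\chi\,d\chi\wedge u^*\eta\Big|\le C\sup|\N\Phi_t|\,\|d\chi\|_{L^2}\sqrt E.
\]
Take a logarithmic cutoff $\chi$ equal to $1$ on $|z|\le r$. This gives
\[
\sqrt{A_0(u_r)}\le\sqrt{A_t(u)}+\frac{CL}{\sqrt{\log(1/r)}}.
\]
Choose $r$ and $\epsilon$ small and apply the mean value inequality for $g_0$. We obtain \eqref{K}, with $\hat g=g_0$ and with $\epsilon,R$ independent of $t\in[0,T)$. Proposition \ref{lower}, applied to \eqref{window} on intervals of a fixed length, now gives $\tr_gg_0\le C$ on $[0,T)$. By \eqref{boxw},
\begin{equation}\label{wlin}
\Box w\le C,\qquad 0\le w\le C(1+t).
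\end{equation}

\emph{Step 2: global existence.} By \eqref{boch}, $|\N\Phi|$ is bounded. If $T<\infty$ then $L<\infty$, so $G$ is bounded by \eqref{wlin} and the flow continues past $T$. Hence $T=\infty$. Theorem \ref{decay} now applies and gives $L<\infty$. So \eqref{wlin} holds for all time.

\emph{Step 3: the upper bound.} We first show that $\int w\,d\mu$ is bounded. Apply \eqref{int} to $q=|\N\Phi|^2$, to $q=w^2$ and to $q=f$. For $w^2$ use $\Box w^2\le Cw-2|\N w|^2$. For $f$ use $f\geq-C(1+t)$, and the bound
\[
\int f\,d\mu\le\mu(M)\log\frac{\operatorname{Vol}(g_t)}{\mu(M)}\le C(1+t),
\]
which follows from Jensen's inequality and \eqref{wlin}. The result is
\begin{equation}\label{L2}
\int_t^{t+1}\!\!\int|\N^+d\Phi|^2d\mu\,dr\le Ce^{-ct},\qquad \int_0^t\!\!\int\left(|\N w|^2+|H|^2\right)d\mu\,dr\le C(1+t)^2.
\end{equation}
In our gauge $\del_t\mu=L_Z\mu+|\N\Phi|^2\mu$. By the definition of $G$,
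\[
|\del_tw|\le C|d\eta|\le C\left(|\N^+d\Phi|+|H||\N\Phi|\right).
\]
Therefore
\[
\frac d{dt}\int w\,d\mu\le C\int\left(|\N^+d\Phi|+|\N\Phi|\left(|H|+|\N w|\right)+|\N\Phi|^2w\right)d\mu.
\]
The right side is integrable on $[0,\infty)$ by Theorem \ref{decay}, \eqref{wlin} and \eqref{L2}. So $\int w\,d\mu\le C$.

Let $W$ be the maximum of $w$ over $M\times[0,t_1]$, attained at $(x,t)$. We may assume $t\geq1$. Put $s=t-1+\frac1{2t}$ and $\nu=\nu_{x,t;s}$. We have $\mu_s\{w>W/2\}\le C/W$. If $W$ is large, then $\nu\{w>W/2\}<\frac12$ by \eqref{mass} and the entropy bound of Theorem \ref{decay}, which does not depend on the gauge. Then \eqref{wlin} gives
\[
W\le\int w_s\,d\nu+C\le\tfrac34W+C.
\]
Thus $w$ is bounded on $M\times[0,\infty)$.

\emph{Step 4: convergence.} Now $G$ is uniformly equivalent to $G(\omega_0)$, so $g_t$ is uniformly equivalent to $g_0$ and bounded in every $C^k$. The same bounds hold for $J$, since $\N^-J=0$. By Theorem \ref{decay} and linear parabolic estimates, $\Phi$ converges exponentially to a constant $\Phi_\infty$, with all derivatives.

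By Proposition \ref{ham}(1), $(g_t,J_t)$ converges exponentially in $C^\infty$ to a generalized K\"ahler structure. The forms $df=\theta+Z^\flat-V^\flat$ converge as well. Passing to the limit in \eqref{pot} shows that the limit is a steady soliton. Finally, the substitution $t=s/(1-s)$ turns the solution into a smooth Hamiltonian deformation for $s\in[0,1]$, generated by $(1-s)^{-2}(\Phi-\Phi_\infty)$. So the limit lies in the initial class.
\end{proof}

\section{Generalized Calabi--Yau manifolds}\label{s:CY}

Suppose that the canonical bundles are holomorphically trivial. The two generalized complex structures have real Poisson tensors proportional to $(I\pm J)g^{-1}$ \cite{GuaK}. Let $\psi_\pm$ be the corresponding closed pure spinors, and write their Mukai volume forms as $e^{-\Psi_\pm}dV_g$. Set
\[
f=\tfrac12(\Psi_++\Psi_-),\qquad \Phi=\tfrac12(\Psi_+-\Psi_-),\qquad \eta=d\Phi\circ J.
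\]
The structure is a generalized Calabi--Yau geometry exactly when $\Phi$ is constant. We use three results of \cite{AFSU}.
\begin{enumerate}
\item The transgression formula $\rho=-d\eta$ holds. (The potential used there is $-2\Phi$.)
\item Holomorphic triviality of the canonical bundles holds throughout the generalized K\"ahler class.
\item A compact generalized Calabi--Yau geometry is K\"ahler and Ricci-flat for both complex structures, and it is unique in its generalized K\"ahler class.
\end{enumerate}

\begin{prop}\label{spinor}
The pair $(f,\Phi)$ is a Ricci potential, and $V=0$.
\end{prop}

\begin{proof}
Let $\psi$ be a closed pure spinor for a generalized complex structure $\mathbb J$, and let $u$ be a function. The section $\mathbb Jdu$ acts on $\psi$ by
\[
d_H(\mathbb Jdu\cdot\psi)=\pm\i\,d_H(du\wedge\psi)=0.
\]
So Hamiltonian vector fields preserve the Mukai volume form (cf.\ \cite{GuaC}). In our case this says that $(I\pm J)\N u$ preserves $e^{-\Psi_\pm}dV_g$ for every $u$. We have $\dv(I\N u)=\theta_I(I\N u)$, and likewise for $J$. Hence
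\[
(\theta_I-d\Psi_\pm)\circ I\pm(\theta_J-d\Psi_\pm)\circ J=0.
\]
Adding the two equations gives $(\theta-df)\circ I=\eta$. That is, $\theta-df=-Z^\flat$, so $V=0$. By \eqref{rho}, the transgression formula and Lemma \ref{lie},
\[
\Rc_f^+=\rho(\cdot,I\cdot)-\N^+(\theta-df)=-d\eta(\cdot,I\cdot)+\N^+Z^\flat=h_\Phi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
By Proposition \ref{spinor}, Theorem \ref{main} applies. Since $V=0$ initially, Proposition \ref{ham} shows that $V$ and $B$ vanish for all time. So the Hamiltonian gauge is the usual gauge fixing $I$, and $\rho=-d\eta$ along the flow. The flow therefore converges exponentially to a structure in the initial class with $\rho=0$.

By (2) this limit has closed pure spinors. By (1) the function $\Phi$ that they define is pluriharmonic for the limiting $J$, hence constant. So the limit is a generalized Calabi--Yau geometry, and (3) gives the remaining assertions.
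\end{proof}

In particular, both complex structures of a compact generalized K\"ahler manifold with holomorphically trivial canonical bundles need no longer be treated as possibly exotic at the end of the flow: the limit is an ordinary K\"ahler Ricci-flat metric on $(M,I)$. The theorem covers all compact nondegenerate generalized K\"ahler manifolds in the sense of \cite{AS}, since their generalized complex structures are of symplectic type.

\begin{thebibliography}{99}

\bibitem{AFSU} V. Apostolov, X. Fu, J. Streets, Y. Ustinovskiy, \emph{The generalized K\"ahler Calabi--Yau problem}, arXiv:2211.09104.

\bibitem{AS} V. Apostolov, J. Streets, \emph{The nondegenerate generalized K\"ahler Calabi--Yau problem}, J. Reine Angew. Math. 777 (2021).

\bibitem{ASU} V. Apostolov, J. Streets, Y. Ustinovskiy, \emph{Variational structure and uniqueness of generalized K\"ahler--Ricci solitons}, Peking Math. J. 6 (2023).

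\bibitem{BS} S. Bu, W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. 331 (1992).

\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler--Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

\bibitem{CL} B. Chow, Y. Liao, \emph{A geometric K\"ahler--Ricci flow proof of the Calabi--Yau theorem}, arXiv:2611.12800.

\bibitem{CG} K. Clancey, I. Gohberg, \emph{Factorization of matrix functions and singular integral operators}, Birkh\"auser, 1981.

\bibitem{For} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

\bibitem{GFJS} M. Garcia-Fernandez, J. Jordan, J. Streets, \emph{Non-K\"ahler Calabi--Yau geometry and pluriclosed flow}, J. Math. Pures Appl. 177 (2023).

\bibitem{GFS} M. Garcia-Fernandez, J. Streets, \emph{Generalized Ricci flow}, University Lecture Series 76, Amer. Math. Soc., 2021.

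\bibitem{GHR} S. J. Gates, C. M. Hull, M. Ro\v cek, \emph{Twisted multiplets and new supersymmetric nonlinear $\sigma$-models}, Nuclear Phys. B 248 (1984).

\bibitem{GS} M. Gibson, J. Streets, \emph{Deformation classes in generalized K\"ahler geometry}, Complex Manifolds 7 (2020).

\bibitem{GuaC} M. Gualtieri, \emph{Generalized complex geometry}, Ann. of Math. 174 (2011).

\bibitem{GuaK} M. Gualtieri, \emph{Generalized K\"ahler geometry}, Comm. Math. Phys. 331 (2014).

\bibitem{Ham} R. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).

\bibitem{HN} H.-J. Hein, A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

\bibitem{IP} S. Ivanov, G. Papadopoulos, \emph{Vanishing theorems and string backgrounds}, Classical Quantum Gravity 18 (2001).

\bibitem{JS} J. Jordan, J. Streets, \emph{On a Calabi-type estimate for pluriclosed flow}, Adv. Math. 366 (2020).

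\bibitem{KS} E. Kopfer, J. Streets, \emph{The stochastic Bochner formula for generalized Ricci flow}, J. Funct. Anal. 284 (2023).

\bibitem{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

\bibitem{OSW} T. Oliynyk, V. Suneeta, E. Woolgar, \emph{A gradient flow for worldsheet nonlinear sigma models}, Nuclear Phys. B 739 (2006).

\bibitem{OAI} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, 2026.

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Pol} E. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. 42 (1993).

\bibitem{Str19} J. Streets, \emph{Classification of solitons for pluriclosed flow on complex surfaces}, Math. Ann. 375 (2019).

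\bibitem{Str23} J. Streets, \emph{Scalar curvature, entropy, and generalized Ricci flow}, Int. Math. Res. Not. (2023).

\bibitem{Str26} J. Streets, \emph{Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.

\bibitem{SSV} J. Streets, C. Strickland-Constable, F. Valach, \emph{Ricci flow on Courant algebroids}, preprint, 2024.

\bibitem{ST1} J. Streets, G. Tian, \emph{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010).

\bibitem{ST2} J. Streets, G. Tian, \emph{Regularity results for pluriclosed flow}, Geom. Topol. 17 (2013).

\bibitem{ST3} J. Streets, G. Tian, \emph{Generalized K\"ahler geometry and the pluriclosed flow}, Nuclear Phys. B 858 (2012).

\bibitem{SU} J. Streets, Y. Ustinovskiy, \emph{Classification of generalized K\"ahler--Ricci solitons on complex surfaces}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

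\bibitem{ZZ} J. Zhang, K. Zhou, \emph{On compact steady pluriclosed soliton surfaces}, arXiv:2608.30638.

\end{thebibliography}

\end{document}
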